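# Orders have subexponentially many monogenizations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an order in a number field of degree $n$ has at most $\exp(O(n^{1-c}))$ inequivalent power bases, where $c>0$ is absolute. The same bound holds for the number of classes of primitive irreducible binary forms with a given ring. The best previous bounds were $\exp(O(n^2))$.

## 1. Introduction

Let $O$ be an order in a number field $K$ of degree $n\ge3$. A *monogenization* of $O$ is an element $\alpha$ with $O=\mathbb Z[\alpha]$, taken up to sign and integer translation. Let $M(n)$ be the largest number of monogenizations of an order of degree $n$.

More generally, let $\beta$ generate $K$, with primitive minimal polynomial $b_0X^n+\dots+b_n$, $b_0>0$. The ring $O_\beta$ of the corresponding binary form has $\mathbb Z$-basis
$$1,\qquad \omega_r=b_0\beta^r+\dots+b_{r-1}\beta\quad(1\le r<n).$$
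It equals $\mathbb Z[\beta]$ if $b_0=1$. A *rational monogenization* of $O$ is a $\mathrm{GL}_2(\mathbb Z)$-class of $\beta$ with $O_\beta=O$. Let $M^*(n)$ be the largest number of these.

**Previous results.** Finiteness for each order is due to Győry [G1] and, for binary forms, to Birch and Merriman. The best uniform bounds are:

- $M(3)\le10$, by Bennett [Be].
- $M(4)\le2760$ and $M^*(4)\le40$, by Bhargava [Bh], using Wood's parametrization [Wo].
- $M(n)\le2^{4(n+5)(n-2)}$, by Evertse [E2].
- $M^*(n)\le2^{5n^2}$, by Evertse and Győry [EG1, Ch. 17], improving on [BEG].

See [EG2] for a survey. Győry [G2] asked whether $M(n)$ grows polynomially or exponentially. Even an exponential upper bound was not known. We prove that the growth is slower than exponential.

**Theorem.** *There is an absolute constant $C$ such that, for all $n\ge3$,*
$$M(n),\ M^*(n)\ \le\ \exp\big(Cn^{1-1/2000}\big).$$

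There is no hypothesis on the Galois group or the discriminant. The exponent is not optimized. We do not prove a polynomial bound, and that question remains open.

**Method.** Wood's idea [Wo] is to regard a binary quartic form as its ring together with extra structure. Geometrically this structure is an embedding of the spectrum in $\mathbb P^1_{\mathbb Z}$. Algebraically it is a generator of the cubic resolvent, whose conjugates differ by $b_0(\beta_1-\beta_2)(\beta_3-\beta_4)$ and its two companions. She relates the two through the conics containing the four points.

Both descriptions have analogues in degree $n$. The algebraic one, for each set of four roots, is the known unit equation for cross ratios. Counting its solutions by the rank of a unit group is what costs $\exp(O(n^2))$, so we use it only to separate solutions and locate their heights (§3).

The count is geometric. Several forms with the same ring embed one scheme in a product of projective lines, and we study the curves through it. If the discriminant is large or the roots cluster strongly, the forms lie in few families of small dimension (§4). Otherwise the roots of two forms equidistribute, either on $\mathbb P^1\times\mathbb P^1$ or on a curve of low degree (§5). This makes large sets of forms nearly equidistant, which a coding argument rules out (§§6–7).

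Section 5 is inspired by equidistribution of small points (see [Yu], and [Ya] for a quantitative form). Its proof is elementary and uses the notion of displacement rank of Kailath, Kung and Morf.

## 2. Notation and quoted results

All implied constants are absolute. By the bounds above, we may assume that $n$ is sufficiently large. We write $\operatorname{avg}$ for a uniform average and $x\mapsto x_i$, $i\in[n]$, for the embeddings $K\to\mathbb C$. Put
$$\langle z\rangle=\sqrt{1+|z|^2},\qquad \rho(z,w)=\frac{|z-w|}{\langle z\rangle\langle w\rangle}.$$
Thus $\rho\le1$ is the chordal metric on $\mathbb P^1(\mathbb C)$.

Let $h(z)$ be the absolute logarithmic height of $(1:z)$, with the Euclidean norm at infinite places. It differs from the Weil height by $O(1)$. For a generator $\beta$ of $K$,
$$h(\beta)=h_f(\beta)+\operatorname{avg}_i\log\langle\beta_i\rangle,\qquad h_f(\beta)=\tfrac1n\log b_0.$$
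For distinct $\beta,\gamma\in K$, the product formula gives
$$-\operatorname{avg}_i\log\rho(\beta_i,\gamma_i)\le h(\beta)+h(\gamma).\tag{1}$$

Fix $O$, with discriminant $D$, and put $\delta=\log|D|/(n(n-1))$. Let $S$ contain one element of least height from each rational monogenization of $O$. For $\beta\in S$ and $i\ne j$, define
$$L_\beta(i,j)=-\log\rho(\beta_i,\beta_j),\qquad t_\beta(i)=\max_{j\ne i}L_\beta(i,j),\qquad T(\beta)=\operatorname{avg}_it_\beta(i).$$
Set $L_\beta(i,i)=t_\beta(i)$. Since $D=b_0^{2n-2}\prod_{i<j}(\beta_i-\beta_j)^2$,
$$\operatorname{avg}_{i\ne j}L_\beta(i,j)=2h(\beta)-\delta.\tag{2}$$

For an ordered quadruple $Q=(i,j,k,l)$ of distinct indices, put
$$\lambda_Q(\beta)=\frac{(\beta_i-\beta_j)(\beta_k-\beta_l)}{(\beta_i-\beta_k)(\beta_j-\beta_l)},\qquad H(\beta)=\operatorname{avg}_Qh(\lambda_Q(\beta)).$$
With $Q'=(i,l,k,j)$ we have $\lambda_Q+\lambda_{Q'}=1$. The Galois group permutes the $\lambda_Q$, so $\operatorname{avg}_Q\log^+|\lambda_Q^{\pm1}|\le H$.

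We use four published results.

**(A) Cross ratios** [E3, §2]. For $\beta,\gamma\in S$, each $\lambda_Q(\gamma)/\lambda_Q(\beta)$ is an algebraic unit. If $\beta\ne\gamma$, then $\beta,\gamma$ are not $\mathrm{GL}_2(\mathbb Q)$-equivalent, and these units are not all $1$.

**(B) Evertse's Roth lemma** [E1, Theorem 3], in a weakened form. Let $m\ge2$, and let $0\ne G\in\mathbb Z[X_1,\dots,X_m]$ have degree at most $r_j$ in $X_j$, where $r_j/r_{j+1}\ge2m^3$. Let $\|G\|$ be the Euclidean norm of its coefficients. Suppose that algebraic numbers $\lambda_j$ satisfy
$$r_jh(\lambda_j)>(3m^3)^m(r_1+\dots+r_m+\log\|G\|)\qquad(1\le j\le m).$$
Then some partial derivative of $G$ of order $(k_j)$, with $\sum k_j/r_j<1$, is nonzero at $(\lambda_1,\dots,\lambda_m)$.

**(C) Sign patterns** (Warren; Pollack–Roy [PR]). Any $m$ real polynomials of degree at most $8$ in $v$ variables realize at most $O(m)^v$ sign patterns in $\{-,0,+\}^m$.

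**(D) Linear Kneser theorem** [HLX]. For nonzero $\mathbb Q$-subspaces $U,V\subset K$, let $UV$ be the span of their products. Then $\dim UV\ge\dim U+\dim V-\dim F$, where $F$ is the field $\{x:xUV\subset UV\}$.

## 3. Cross ratios

**Lemma 1.** *For $\beta\in S$, we have $1+h(\beta)\asymp1+\delta+H(\beta)$.*

*Proof.* The lower bound follows from (2) and $H\ll h+1$. For the upper bound we use reduction theory in the style of Julia. For $g\in\mathrm{SL}_2(\mathbb R)$, put
$$h_g(\beta)=h_f(\beta)+\operatorname{avg}_i\log\|g(\beta_i,1)^t\|.$$
The $\beta_i$ are distinct, so $h_g\to\infty$ as $g\to\infty$. Choose a minimizing $g$, and view $z_i=g\beta_i$ on the unit sphere.

The first-order conditions say that two coordinates of the barycentre of the $z_i$ vanish. The third vanishes by complex conjugation. Hence $\operatorname{avg}_k\rho(w,z_k)^2=1/2$ for every $w$, and at least $n/3$ indices $k$ have $\rho(w,z_k)\ge1/2$.

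Given $i\ne j$, at least a tenth of the quadruples $(i,j,k,l)$ therefore have $\rho(z_i,z_k),\rho(z_j,z_l)\ge1/2$. For these, $|\lambda_Q|\le4\rho(z_i,z_j)$. As in (2),
$$2h_g(\beta)-\delta=-\operatorname{avg}_{i\ne j}\log\rho(z_i,z_j)\le10H(\beta)+\log4.$$

By lattice reduction, $g=\kappa g_1g_0$, where $\kappa\in \mathrm{SO}_2$, $g_0\in\mathrm{SL}_2(\mathbb Z)$, and $g_1$ has bottom row $(0,y)$ with $\|g_1^{-1}\|\ll y$. Then $h_g(\beta)=h_{g_1}(g_0\beta)\ge\log y$. So
$$h(\beta)\le h(g_0\beta)\le h_g(\beta)+\log y+O(1)\le2h_g(\beta)+O(1).\qquad\square$$

**Lemma 2.** *For distinct $\beta,\gamma\in S$, put $u_Q=\lambda_Q(\gamma)/\lambda_Q(\beta)$ and $\theta=\operatorname{avg}_Q\big|\log|u_Q|\big|$. Then*
$$H(\beta)\ll1+\theta\ll1+\operatorname{avg}_{i\ne j}|L_\beta(i,j)-L_\gamma(i,j)|.$$

*Proof.* The second inequality holds because $\log|\lambda_Q|$ is a signed sum of four values of $L$.

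Call $Q$ *good* if $u_Q\ne1$. For good $Q$ we have $u_Q\ne u_{Q'}$ and $\lambda_Q(\beta)=(1-u_{Q'})/(u_Q-u_{Q'})$, as in the gap principle of [BeS]. The $u_Q$ are units permuted by the Galois group, so $\operatorname{avg}h(u_Q)\ll1+\theta$. Good quadruples thus contribute $O(1+\theta)$ to $H(\beta)$.

Suppose $Q=(i,j,k,l)$ is not good. Then there is a Möbius map $g$ over $\overline{\mathbb Q}$ such that $Y=\{m:g\beta_m=\gamma_m\}$ contains $i,j,k,l$. If $|Y|>n/2+1$, then $Y$ meets each of its Galois translates in at least three indices. This makes $g$ rational, contrary to (A). So $|Y|\le n/2+1$.

For each $m\notin Y$, the quadruples $(i,j,m,l)$ and $(i,m,k,l)$ are good, and
$$\lambda_{(i,j,k,l)}=\lambda_{(i,j,m,l)}\lambda_{(i,m,k,l)}.$$
Take heights, average over $m\notin Y$, and sum over $Q$. The remaining quadruples then also contribute $O(1+\theta)$. $\square$

**Lemma 3.** *The numbers $1+H(\beta)$, $\beta\in S$, meet at most $n^{O(1)}$ dyadic intervals $[2^j,2^{j+1})$. The same holds for the numbers $1+h(\beta)$.*

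*Proof.* By Lemma 1, it suffices to treat $H$. The number $1+H$ is within a factor $n^4$ of $1+\max_Qh(\lambda_Q)$. So we may fix $Q$ and prove the assertion for $1+h(\lambda)$, where $\lambda=\lambda_Q(\beta)$. These $\lambda$ lie in a fixed field $F$ of degree $d\le n^4$. We use Roth's method without dividing the solutions into approximation classes.

Let $h_0$ be their least height, and let $m=800d^3$. If more than a sufficiently large multiple of $m\log m$ intervals occur, we can choose $\lambda_1,\dots,\lambda_m$ whose heights satisfy
$$h_1\ge C_1m^{10m}(1+h_0),\qquad h_{j+1}\ge4m^3h_j,$$
with $C_1$ a large absolute constant. Put $r_j=\lceil B/h_j\rceil$ with $B$ very large, and $r=\sum r_j\le2mB/h_1$.

For $c\in\{0,1,\infty\}$, the height $h(\lambda)$ equals $-\operatorname{avg}_{\sigma:F\to\mathbb C}\log\rho(\sigma\lambda,c)$, plus a contribution from finite places, plus $O(1)$. By (A), the finite contribution is the same for all our $\lambda$. It therefore lies between $0$ and $h_0+O(1)$.

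Let $c_{j\sigma}\in\{0,1,\infty\}$ be nearest to $\sigma\lambda_j$, and put $w_{j\sigma}=-h_j^{-1}\log\rho(\sigma\lambda_j,c_{j\sigma})$. Summing over the three values of $c$ gives
$$2.9\le\operatorname{avg}_\sigma w_{j\sigma}\le3.1,\qquad 0\le w_{j\sigma}\le4d.$$

For $c=0,1,\infty$, use the coordinates $(U,V)=(X,Y),(X-Y,Y),(Y,X)$ respectively. We seek an integer form $G$ of degree $r_j$ in $(X_j,Y_j)$. For each $\sigma$, expand $G$ in the coordinates belonging to the $c_{j\sigma}$. Require the coefficient of $\prod U_j^{i_j}V_j^{r_j-i_j}$ to vanish whenever
$$\sum_jw_{j\sigma}(i_j/r_j-1/2)<-m/10.$$
By Chebyshev's inequality, this concerns a fraction at most $400d^2/m=1/(2d)$ of the monomials for each $\sigma$. So there are at most half as many equations as unknowns. Their coefficients are integers of size at most $2^r$. Siegel's lemma gives $G\ne0$ with $\|G\|\le8^r$.

By (B), some divided derivative $G^*$ in the $X_j$, of order $(k_j)$ with $\sum k_j/r_j<1$, is nonzero at the point $\boldsymbol\lambda=((\lambda_j,1))_j$. It has integer coefficients of size $e^{O(r)}$. Differentiation lowers the exponent of $U_j$ by at most $k_j$, and $h_j\ge B/r_j$. Hence
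$$\log\frac{|\sigma G^*(\boldsymbol\lambda)|}{\prod_j\langle\sigma\lambda_j\rangle^{r_j-k_j}}\le-B\Big(\frac12\sum_jw_{j\sigma}-\frac m{10}-4d\Big)+O(r).$$
The average over $\sigma$ of the right side is at most $-1.3mB$. By the product formula, that of the left side is at least $-\sum r_jh_j\ge-1.1mB$. This is a contradiction. $\square$

**Lemma 4.** *Let $W\subset K$ be a $\mathbb Q$-subspace of dimension $p\ge1$. At most $n^{O(p)}$ elements $\beta\in S$ satisfy $\beta W\cap W\ne0$.*

*Proof.* By Lemma 3, we may assume $H_0\le1+H(\beta)<2H_0$ for a fixed $H_0$. Then $\big|\log|\lambda_Q|\big|\le2n^4H_0$. Write $\beta=v/w$ with $v,w\in W$. Each $\lambda_Q$ is a quotient of fixed quartic polynomials in the $2p$ coordinates of $(v,w)$.

Record the position of every $\lambda_Q$ relative to the circles $|z|=e^{jH_0/n}$, $|j|\le2n^5$, and the $n$ lines $e^{\pi\sqrt{-1}j/n}\mathbb R$. By (C), there are $n^{O(p)}$ records.

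If distinct $\beta,\gamma$ have the same record, then $\big|\log|u_Q|\big|\le H_0/n$ and $|\arg u_Q|\le\pi/n$ for all $Q$. Lemma 2 gives $H_0\ll1$, so $|u_Q-1|<1$ for all $Q$. The algebraic integers $u_Q-1$ are permuted by the Galois group, so they all vanish. This contradicts (A). $\square$

## 4. Large discriminant or strong clustering

For the rest of the paper, put
$$A=\lceil n^{1/1900}\rceil,\qquad a=A^{37},\qquad\text{so that }a^{50}\le n.$$
Fix a power of two $R\ge1$, and let $S_R=\{\beta\in S:R\le1+h(\beta)<2R\}$. Call $\beta\in S_R$ *tame* if
$$T(\beta)+n\delta\le A^4R.$$

**Proposition 5.** *At most $\exp(O(n\log n/A))$ elements of $S_R$ are not tame.*

*Proof.* Let $m=\lceil n/A\rceil$. For a non-tame $\beta$, record $m$ indices $i$ with the largest values $t_\beta(i)$. For each, record a nearest neighbour $\nu(i)$ and the weight $\tau_i=R\lfloor t_\beta(i)/R\rfloor$. By (2), $t_\beta(i)\le4n^2R$, so there are $n^{O(m)}$ records. Fix one, and let $\mathcal C$ be the set of non-tame elements having it.

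The edges $\{i,\nu(i)\}$ form a multigraph with at most one cycle in each component. Delete a lightest edge of each cycle. The remaining forest has total weight $\tau\ge m(T(\beta)-R)/2$ for every $\beta\in\mathcal C$.

Write $V_\beta=\mathbb Q+\mathbb Q\beta$ and $k=A^2$. We claim that
$$V_{\beta^{(1)}}\cdots V_{\beta^{(k)}}\ne K\qquad\text{for all }\beta^{(1)},\dots,\beta^{(k)}\in\mathcal C,\tag{3}$$
with repetitions allowed.

First, the fractional ideal $O+O\beta$ is invertible; it is the pullback of $\mathcal O(1)$ in Wood's description. To check this directly, put $\omega_0=0$ and $\omega_n=-b_n$. Then $\beta(\omega_r+b_r)=\omega_{r+1}$ for $0\le r<n$. So the product of $O+O\beta$ and $O\cap\beta^{-1}O$ contains every $b_r$, and hence equals $O$. By Gauss's lemma, $O+O\beta$ has norm $1/b_0$.

Suppose (3) fails. Choose a basis of $K$ among the products $\prod_{s\in I}\beta^{(s)}$, $I\subset[k]$. These lie in the invertible ideal $\prod_s(O+O\beta^{(s)})$. So the determinant of their matrix of conjugates has modulus at least
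$$|D|^{1/2}\exp\Big(-n\sum_sh_f(\beta^{(s)})\Big).$$

Divide row $i$ by $\prod_s\langle\beta^{(s)}_i\rangle$. It becomes a coordinate projection of the unit vector $\bigotimes_s\big((1,\beta_i^{(s)})/\langle\beta_i^{(s)}\rangle\big)$. Two rows joined by an edge of weight $\tau_i$ therefore differ, up to a phase, by a vector of norm at most $2ke^{-\tau_i}$. Row operations along the forest and Hadamard's inequality give
$$\tfrac12n(n-1)\delta+\tau\le2nkR+n\log(2k).$$
For $\beta\in\mathcal C$, the left side is at least
$$\frac n{2A}\big(n\delta+T(\beta)\big)-\frac{nR}2>\frac{nR}{2}(A^3-1).$$
Since $k=A^2$, this is a contradiction, proving (3).

Start with $W=V_\beta$ for some $\beta\in\mathcal C$. Whenever $\gamma W\cap W=0$ for some $\gamma\in\mathcal C$, replace $W$ by $WV_\gamma$, which doubles its dimension. We end with a product $W$ of $r\le\log_2n$ spaces such that $\gamma W\cap W\ne0$ for all $\gamma\in\mathcal C$. By (3), $W^{\lfloor k/r\rfloor}\ne K$.

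If $W^{j+1}\ne K$, its stabilizer $F$ is a proper subfield. As $W$ contains $1$ and a generator of $K$, we have $\dim FW\ge2\dim F$. Applying (D) to $W^j$ and $FW$ gives
$$\dim W^{j+1}\ge\dim W^j+\tfrac12\dim W.$$
Thus $\dim W\ll n\log n/A^2$, and Lemma 4 finishes the proof. $\square$

## 5. Equidistribution

Let $\mathcal T$ be the set of tame elements of $S_R$, and put $\Lambda=A^9R$. In §§5–6, each $\beta\in\mathcal T$ is given an arbitrary complex Möbius transformation $z_\beta$. Define
$$f_\beta(y)=\min(\Lambda,\log^+|z_\beta(y)|),\qquad v_\beta=(f_\beta(\beta_i))_i\in[0,\Lambda]^n.$$
On these vectors we use the norm $\|v\|_1=\operatorname{avg}_i|v_i|$.

### 5.1 Three tools

Given a space of functions with a chosen basis, let $\mathrm{Ev}_J$ be its evaluation matrix on a set $J$, with rows indexed by $J$.

**Lemma 6.** *Let $W$ be an $N$-dimensional complex space of rational functions. Let $J,Y$ be sets of $N$ points at which they are regular, with $\mathrm{Ev}_J,\mathrm{Ev}_Y$ invertible. Let $\varphi$ be an invertible rational function with $\big|\log|\varphi|\big|\le\Theta$ on $J\cup Y$ and $\dim(W\cap\varphi W)\ge N-u$. Suppose $B$ is obtained from $\mathrm{Ev}_J\mathrm{Ev}_Y^{-1}$ by positive row and column scalings and has entries of modulus at most $1$. Then*
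$$\big|\operatorname{avg}_J\log|\varphi|-\operatorname{avg}_Y\log|\varphi|\big|\le\log N-\frac{\log|\det B|}N+\frac{2u\Theta}N.$$

*Proof.* Let $D_J,D_Y$ be the diagonal matrices of values of $\varphi$. The matrix $B_0=\mathrm{Ev}_J\mathrm{Ev}_Y^{-1}$ sends $\psi|_Y$ to $\psi|_J$ for $\psi\in W$. So $D_JB_0-B_0D_Y$ kills $\psi|_Y$ whenever $\psi,\varphi\psi\in W$. It follows that $D_JB-BD_Y$ has rank at most $u$.

Each of $D_JBD_Y^{-1}$ and $D_J^{-1}BD_Y$ thus differs from $B$ by a matrix of rank at most $u$. All but $u$ of its singular values are at most $N$, and the others are at most $Ne^{2\Theta}$. Take determinants. $\square$

**A test function.** Given $\beta,\gamma\in\mathcal T$, an integer $s\ge1$, and at most $n^2$ points $(y,y')\in\mathbb C^2$, there is a rational function $\varphi$ satisfying
$$\log|\varphi(y,y')|=s|f_\beta(y)-f_\gamma(y')|+O(\log n)\tag{4}$$
at these points. Its numerator and denominator have degree at most $2s$ in each variable and do not vanish at these points.

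Indeed, for any $n^2$ pairs $(X,Y)$ of complex numbers, some $\zeta$ of modulus $1$ satisfies $|X+\zeta Y|\gg n^{-2}\max(|X|,|Y|)$ for all of them. So for suitable $\zeta_1,\zeta_2$, the function
$$F=\frac{z_\beta^s+\zeta_1}{e^{-s\Lambda}z_\beta^s+\zeta_2}$$
has $\log|F|=sf_\beta+O(\log n)$ at the given points. Construct $F'(y')$ similarly for $\gamma$, and take $\varphi=(F+\zeta_3F')^2/(FF')$ with suitable $\zeta_3$. For this function, $\Theta\ll s\Lambda$.

**Interpolation weights.** For $\beta\in\mathcal T$ and $I\subset[n]$ of size $k$, put
$$w_\beta(i)=\langle\beta_i\rangle^{k-1}\exp\Big(t_\beta(i)-\sum_{j\in I}L_\beta(i,j)\Big).$$
For $j\in I$, the product $\langle\beta_i\rangle^{k-1}\prod_{l\in I\setminus\{j\}}\rho(\beta_i,\beta_l)$ is at most $w_\beta(i)$, with equality if $i=j$. So the Lagrange polynomials $\ell_j$ for the nodes $(\beta_j)_{j\in I}$ satisfy
$$|\ell_j(\beta_i)|\le w_\beta(i)/w_\beta(j).\tag{5}$$

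Let $\mathcal V_\beta(I)$ be the modulus of the Vandermonde determinant of these nodes. Define
$$\Delta_\beta(I)=(k-1)h_f(\beta)+\operatorname{avg}_{i\in[n]}\log w_\beta(i)-\operatorname{avg}_{j\in I}\log w_\beta(j)+\tfrac1k\log\mathcal V_\beta(I).$$
Choose $I$ uniformly at random, and put $\bar L=2h(\beta)-\delta$. The first two terms together have expectation at most $(k-1)(h(\beta)-\bar L)+T(\beta)$. The last two sum to $\frac1{2k}\sum_{j\ne l\in I}L_\beta(j,l)$, which has expectation $(k-1)\bar L/2$. The multiples of $h(\beta)$ cancel, leaving
$$\mathbb E\,\Delta_\beta(I)\le T(\beta)+\tfrac12(k-1)\delta\le A^4R.\tag{6}$$
The essential point is that this bound does not grow with $k$.

### 5.2 Unrelated pairs

Call $\beta,\gamma$ *related* if some nonzero polynomial over $\mathbb Q$, of degree at most $a$ in each variable, vanishes at $(\beta,\gamma)$.

**Proposition 7.** *If $\beta,\gamma\in\mathcal T$ are unrelated, then*
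$$\|v_\beta-v_\gamma\|_1=\operatorname{avg}_{i,j}|f_\beta(\beta_i)-f_\gamma(\gamma_j)|+O(R/A^{12}).$$

*Proof.* Let $W$ have as basis the monomials $y^ry'^{\,r'}$ with $0\le r,r'<a$, so $N=a^2$. Their values at $(\beta,\gamma)$ are linearly independent over $\mathbb Q$. Hence some set $J_0$ of $N$ points $(\beta_i,\gamma_i)$ has $\det\mathrm{Ev}_{J_0}\ne0$.

Let $J$ be a random Galois conjugate of $J_0$. By transitivity, each of the $n$ points is equally likely to lie in $J$. The product formula gives
$$\mathbb E\log|\det\mathrm{Ev}_J|\ge-N(a-1)\big(h_f(\beta)+h_f(\gamma)\big).$$

Choose $a$-element sets $I,I'\subset[n]$ uniformly, independently of each other and of $J$. Let $Y=\{(\beta_j,\gamma_{j'}):j\in I,\ j'\in I'\}$. Then $|\det\mathrm{Ev}_Y|=(\mathcal V_\beta(I)\mathcal V_\gamma(I'))^a$.

The entries of $\mathrm{Ev}_J\mathrm{Ev}_Y^{-1}$ are products of values of two Lagrange polynomials. Divide row $i$ by $w_\beta(i)w_\gamma(i)$, and multiply column $(j,j')$ by $w_\beta(j)w_\gamma(j')$. By (5), the resulting matrix $B$ has entries of modulus at most $1$. By (6),
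$$-\tfrac1N\mathbb E\log|\det B|\le\mathbb E\Delta_\beta(I)+\mathbb E\Delta_\gamma(I')\le2A^4R.$$

Take $\varphi$ as in (4) for all the points $(\beta_i,\gamma_j)$, with $s=A^{16}$. Multiples of its numerator show that $\dim(W\cap\varphi W)\ge(a-2s)^2$, so we may take $u=4sa$. Take expectations in Lemma 6 and divide by $s$. The error is
$$O(A^4R/s+s\Lambda/a)=O(R/A^{12}).\qquad\square$$

### 5.3 Points on a curve

Fix $\alpha\in\mathcal T$. For $\beta\in\mathcal T$ related to $\alpha$, choose an irreducible primitive $P_\beta\in\mathbb Z[x,y]$ of degree at most $a$ in each variable with $P_\beta(\alpha,\beta)=0$. It involves both variables, since $a<n$.

Any other such relation is a multiple of $P_\beta$. Otherwise a nonzero resultant of degree at most $2a^2<n$ would vanish at $\alpha$. In particular, $\partial_yP_\beta(\alpha,\beta)\ne0$. Also, the coefficients of $P_\beta$ are proportional to minors of the matrix $(\alpha_i^r\beta_i^{r'})$, of size less than $(a+1)^2$. Each row has height $O(aR)$, so
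$$\log\|P_\beta\|\ll a^3R.\tag{7}$$

By Hensel's lemma, $P_\beta(x,y)$ has a root $y_\beta\in K[[x-\alpha]]$ with constant term $\beta$. Put
$$E_\beta=\mathbb Q(x,y_\beta)\subset K((x-\alpha)).$$
This field has degree at most $a$ over both $\mathbb Q(x)$ and $\mathbb Q(y_\beta)$. Let $p_\beta(x)$ be the leading coefficient of $P_\beta$ in $y$. Then $p_\beta(\alpha)\ne0$. Both $p_\beta$ and $p_\beta y_\beta$ are integral over $\mathbb Q[x]$ and have polar divisor at most $a(x)_\infty$.

For a finite extension $E/\mathbb Q(x)$, let $Z_E$ be the complex points of the smooth projective curve over $\mathbb Q$ with function field $E$. It may be disconnected. Let $\Omega_E\subset Z_E$ be the set of points where $x\in\{\alpha_1,\dots,\alpha_n\}$.

**Proposition 8.** *Let $\beta,\gamma\in\mathcal T$ be related to $\alpha$, and let $E=E_\beta E_\gamma$. On $\Omega_E$, the map $x$ is unramified and $y_\beta,y_\gamma$ are finite. Moreover,*
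$$\|v_\beta-v_\gamma\|_1=\operatorname{avg}_{q\in\Omega_E}\big|f_\beta(y_\beta(q))-f_\gamma(y_\gamma(q))\big|+O(R/a).$$

*Proof.* Let $d=[E:\mathbb Q(x)]\le a^2$. Choose a basis $e_1,\dots,e_d$ of $E/\mathbb Q(x)$ among the monomials $y_\beta^ry_\gamma^{r'}$ with $r,r'<a$. The basis $(p_\beta p_\gamma)^ae_l$ consists of elements integral over $\mathbb Q[x]$. Its discriminant is a nonzero polynomial of degree at most $4a^4<n$, so it vanishes at no $\alpha_i$. This proves the first assertions. It also shows that the matrix $G_i=(e_l(q))_{q,l}$, where $q$ runs over the $d$ points above $\alpha_i$, is invertible.

By (7), $y_\beta(q)$ and $y_\gamma(q)$ have height $O(a^3R)$. So the entries of $G_i$ have height $O(a^4R)$, and by Cramer's rule those of $G_i^{-1}$ have height $O(a^8R)$. Put $g_i=\log^+\|G_i\|+\log^+\|G_i^{-1}\|$, using operator norms. The $G_i$ are Galois conjugate up to row order, so
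$$\operatorname{avg}_ig_i\ll a^{12}R.$$

Let $k=\lfloor n/(2d)\rfloor$. Let $W$ be the complex span of the $x^re_l$ with $0\le r<k$, so $N=kd\asymp n$. The functions $y_\beta,y_\gamma$ have degree at most $a^2$ on $Z_E$. Hence $W$ lies in the Riemann–Roch space of
$$\mathfrak D=k(x)_\infty+a(y_\beta)_\infty+a(y_\gamma)_\infty,\qquad\deg\mathfrak D\le N+2a^3<n.$$

The inclusion $E\subset K((x-\alpha))$ gives $n$ conjugate points $q_i\in\Omega_E$ at which $(x,y_\beta,y_\gamma)=(\alpha_i,\beta_i,\gamma_i)$. A nonzero rational combination of the basis of $W$ has fewer than $n$ zeros. So the values of this basis in $K$ are linearly independent over $\mathbb Q$, and some set of $N$ points $q_i$ has an invertible evaluation matrix. Let $J$ be a random Galois conjugate of this set. The product formula gives
$$\tfrac1N\mathbb E\log|\det\mathrm{Ev}_J|\ge-(k-1)h_f(\alpha)-4aR.$$

Independently, choose a uniformly random $k$-element set $I\subset[n]$. Let $Y$ be the union of the fibres above $\alpha_j$, $j\in I$. Then
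$$|\det\mathrm{Ev}_Y|=\mathcal V_\alpha(I)^d\prod_{j\in I}|\det G_j|.$$
In $\mathrm{Ev}_J\mathrm{Ev}_Y^{-1}$, the block belonging to $q_i$ and the fibre above $\alpha_j$ is a row of $\ell_j(\alpha_i)G_iG_j^{-1}$. Divide row $i$ by $w_\alpha(i)e^{g_i}$, and multiply the columns above $\alpha_j$ by $w_\alpha(j)e^{-g_j}$. By (5), the resulting $B$ has entries of modulus at most $1$, and
$$-\tfrac1N\mathbb E\log|\det B|\le\mathbb E\Delta_\alpha(I)+4aR+3\operatorname{avg}_ig_i\ll a^{12}R.$$

Take $\varphi=\varphi(y_\beta,y_\gamma)$ as in (4) on $\Omega_E$, with $s=\lfloor\sqrt n\rfloor$. Every component of $Z_E$ meets $\Omega_E$, so $\varphi$ is invertible. Its degree is at most $4sa^2$. Both $W$ and $\varphi W$ lie in the Riemann–Roch space of $\mathfrak D+(\varphi)_\infty$. As $Z_E$ has at most $d$ components, this space has dimension at most $N+2a^3+4sa^2+d$. Thus we may take $u\ll a^3s$.

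Take expectations in Lemma 6 and divide by $s$. Since $a^{50}\le n$, the error is
$$O(a^{12}R/s+a^3s\Lambda/n)=O(R/a).\qquad\square$$

## 6. Counting the vectors $v_\beta$

Put $\varepsilon=R/A^6$. The next lemma adapts Plotkin's argument from coding theory.

**Lemma 9.** *Let $\Lambda/n\le\eta\le\varepsilon/20$. Let $X\subset[0,\Lambda]^n$ be finite. Suppose that all $\|\cdot\|_1$-distances between distinct members are at least $\varepsilon$ and lie within $\eta$ of one number $\kappa$. Then*
$$\log|X|\ll(1+n\eta/\varepsilon)\log n.$$

*Proof.* Assume $|X|\ge2$, and round all coordinates down to multiples of $\eta$. Distinct vectors now have distance within $2\eta$ of $\kappa$. Let $V_i=\mathbb E|v_i-v_i'|$ for independent uniform $v,v'\in X$.

Let $m=\lceil4n\eta/\varepsilon\rceil+1$. Partition $X$ by the values of the $m$ coordinates with largest $V_i$. There are at most $(n+1)^m$ parts. Now choose $v$ uniformly in $X$, and $v'$ uniformly in the part containing $v$.

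The selected coordinates contribute nothing to $\mathbb E\|v-v'\|_1$. For any other coordinate, $\mathbb E|v_i-v_i'|\le V_i$. This follows from the law of total variance, because $V_i=2\int_0^\infty\operatorname{Var}(\mathbf 1_{v_i>t})\,dt$. Also, $v=v'$ with probability at most $(n+1)^m/|X|$. Thus
$$(\kappa-2\eta)\Big(1-\frac{(n+1)^m}{|X|}\Big)\le\Big(1-\frac mn\Big)(\kappa+2\eta).$$
Since $(\kappa-2\eta)/(\kappa+2\eta)\ge1-4\eta/\varepsilon$, we get $|X|\le n(n+1)^m$. $\square$

**Proposition 10.** *If $\mathcal F\subset\mathcal T$ and $\|v_\beta-v_\gamma\|_1\ge\varepsilon$ for all distinct $\beta,\gamma\in\mathcal F$, then*
$$\log|\mathcal F|\ll n\log n/A^6.$$

*Proof.* **Step 1: unrelated elements.** Take a maximal pairwise unrelated subset of $\mathcal F$. Partition it by the multiset of coordinates of $v_\beta$, rounded to multiples of $R/A^{12}$. There are $n^{O(A^{21})}$ parts. By Proposition 7, the distances within a part are constant up to $O(R/A^{12})$. By Lemma 9, the subset has size $\exp(O(n\log n/A^6))$.

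Every element of $\mathcal F$ is related to a member of this subset. So it remains to prove the same bound for the set $\mathcal N\subset\mathcal F$ of elements related to a fixed $\alpha$.

If $R\le a^2$, then (7) leaves $\exp(O(a^7))$ possibilities for $P_\beta$, each giving at most $a$ values of $\beta$. This suffices, so assume $R>a^2$.

**Step 2: linearly disjoint elements.** Let $E_0\supset\mathbb Q(x)$. Let $\mathcal G\subset\mathcal N$ be a nonempty set whose fields $E_\beta$ contain $E_0$ and are pairwise linearly disjoint over it. We claim that
$$|\mathcal G|\le M_0:=\exp(O(n\log n/A^{31})).\tag{8}$$

We may fix $e=[E_\beta:E_0]\le a$. Let $U\subset E_0$ be the space of functions with polar divisor at most $a^2(x)_\infty$. Then $\dim_{\mathbb Q}U\ll a^3$. The minimal polynomial of $y_\beta$ over $E_0$, multiplied by $p_\beta^e$, has coefficients in $U$.

Substitute $y=z_\beta^{-1}(Z)$ and clear the denominator. We obtain $\sum_{r=0}^ec_rZ^r$ with $c_r\in U\otimes\mathbb C$. At each $\xi\in\Omega_{E_0}$, this polynomial is nonzero. Its $e$ roots in $\mathbb P^1(\mathbb C)$ are the values $z_\beta(y_\beta(q))$, for $q\in\Omega_{E_\beta}$ above $\xi$.

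For each $\xi$ and each $\tau\in(R/a)\mathbb Z\cap[0,\Lambda]$, record the least $r$ maximizing $|c_r(\xi)|e^{r\tau}$. The record is determined by the signs of $n^{O(1)}$ quadratic polynomials in the $O(a^4)$ real coordinates of $(c_r)$. By (C), there are $n^{O(a^4)}$ records.

The function $\max_r(\log|c_r(\xi)|+r\tau)$ is within $O(a)$ of the logarithmic Mahler measure of $\sum c_r(\xi)e^{r\tau}Z^r$. The latter is convex in $\tau$, with slope the number of roots satisfying $\log|Z|<\tau$. Suppose $r$ is maximizing at $\tau$, and let $C_2$ be a large absolute constant. Comparing values at $\tau$ and $\tau\pm C_2a$ shows that:

- at most $r$ roots have $\log|Z|<\tau-C_2a$;
- at least $r$ roots have $\log|Z|\le\tau+C_2a$.

So the record determines the sorted list of values $f_\beta(y_\beta(q))$ above each $\xi$, up to $O(a+R/a)=O(R/a)$.

For distinct $\beta,\gamma\in\mathcal G$, linear disjointness and the absence of ramification give
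$$\Omega_{E_\beta E_\gamma}=\Omega_{E_\beta}\times_{\Omega_{E_0}}\Omega_{E_\gamma}.$$
Hence the average in Proposition 8 depends only on these lists. Among elements with a given record, the distances $\|v_\beta-v_\gamma\|_1$ are therefore constant up to $O(R/a)$. Lemma 9 proves (8).

**Step 3: enlarging the common subfield.** Put $\mathcal N(E_0)=\{\beta\in\mathcal N:E_\beta\supset E_0\}$. Choose a maximal $\mathcal G\subset\mathcal N(E_0)$ as in Step 2.

For every other $\beta\in\mathcal N(E_0)$, the field $E_\beta$ is not linearly disjoint over $E_0$ from some $E_\gamma$, $\gamma\in\mathcal G$. It therefore meets the Galois closure of $E_\gamma/E_0$ in a field $E_1\supsetneq E_0$. A group of order at most $a!$ has at most $(a!)^{\log_2a!}\le \exp(a^3)$ subgroups. Consequently,
$$|\mathcal N(E_0)|\le M_0\Big(1+\exp(a^3)\max_{E_1\supsetneq E_0}|\mathcal N(E_1)|\Big).$$
Each enlargement at least doubles the degree over $\mathbb Q(x)$, and $\mathcal N(E_1)$ is empty once this degree exceeds $a$. Starting from $E_0=\mathbb Q(x)$, we get
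$$\log|\mathcal N|\ll(\log M_0+a^3)\log a\ll n/A^6.\qquad\square$$

By taking a maximal $\varepsilon$-separated subset, we conclude the following. For any choice of the maps $z_\beta$, the set $\mathcal T$ splits into $\exp(O(n\log n/A^6))$ parts on each of which $\|v_\beta-v_\gamma\|_1\le2\varepsilon$.

## 7. Proof of the theorem

We assign $A^5+6$ Möbius maps to each $\beta\in\mathcal T$. Write $f^\nu_\beta$ and $v_\beta^\nu$ for the corresponding functions and vectors.

**The first $A^5$ maps recover $L_\beta$.** Choose indices $l_1,\dots,l_{A^5}$. Let the $\nu$-th map be a rotation of the sphere sending $\beta_{l_\nu}$ to $\infty$. Then
$$f^\nu_\beta(y)=\min\big(\Lambda,-\log\rho(y,\beta_{l_\nu})\big)+O(1).$$
For $i\ne j$, put
$$\widetilde L_\beta(i,j)=\max_{\nu\le A^5}\min\big(f_\beta^\nu(\beta_i),f_\beta^\nu(\beta_j)\big).$$
The triangle inequality gives $\widetilde L_\beta\le L_\beta+O(1)$. It also gives $\widetilde L_\beta(i,j)\ge\min(\Lambda,L_\beta(i,j))-O(1)$, unless $\beta_j$ is strictly closer to $\beta_i$ than every $\beta_{l_\nu}$ is. For fixed $i$ and independent uniform $j,l_1,\dots,l_{A^5}$, this exception has probability at most $A^{-5}$.

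Further, $L_\beta(i,j)>\Lambda$ implies $t_\beta(j)>\Lambda$, which holds for a fraction at most $T(\beta)/\Lambda$ of the indices $j$. In all cases $L_\beta(i,j)\le t_\beta(i)$. So the $l_\nu$ can be chosen, depending on $\beta$, with
$$\operatorname{avg}_{i\ne j}|L_\beta-\widetilde L_\beta|\ll1+\frac{T(\beta)}{A^5}+\frac{T(\beta)^2}\Lambda\ll1+\frac RA.\tag{9}$$

**The last six maps recover positions.** Take fixed rotations sending the six endpoints of the coordinate axes of the sphere to $\infty$. If $f^+,f^-$ belong to the two ends of an axis, the coordinate of $y$ along that axis is
$$\tanh f^+(y)-\tanh f^-(y)+O(e^{-\Lambda}).\tag{10}$$

Apply the conclusion of §6 for each $\nu$, and take the common refinement. This splits $\mathcal T$ into $\exp(O(n\log n/A))$ parts, on each of which $\|v^\nu_\beta-v^\nu_\gamma\|_1\le2\varepsilon$ for every $\nu$.

Suppose a part contains distinct $\beta,\gamma$. Then $\operatorname{avg}_{i\ne j}|\widetilde L_\beta-\widetilde L_\gamma|\le4A^5\varepsilon=4R/A$. By (9) and Lemma 2, $H(\beta)\ll1+R/A$. Lemma 1 and tameness now give
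$$R\ll1+R/A+A^4R/n,$$
so $R\ll1$. By (10), it follows that $\operatorname{avg}_i\rho(\beta_i,\gamma_i)\ll1/A$. Jensen's inequality and (1) yield
$$\log A-O(1)\le h(\beta)+h(\gamma)\ll1,$$
which is false for large $n$. So each part has at most one element.

Together with Proposition 5, this gives $|S_R|\le\exp(O(n\log n/A))$. By Lemma 3, only $n^{O(1)}$ values of $R$ occur. Hence
$$M^*(n)\le\exp\big(O(n^{1-1/1900}\log n)\big)\le\exp\big(O(n^{1-1/2000})\big).$$

Finally, we pass to monogenizations as Bhargava does in degree four. Suppose $O=\mathbb Z[\alpha]=\mathbb Z[\beta]$, where $\beta=(p\alpha+q)/(r\alpha+s)$ with integers satisfying $ps-qr=\pm1$. Since $\beta$ is integral, $(r,s)$ solves the Thue equation $N_{K/\mathbb Q}(r\alpha+s)=\pm1$. The pair $(r,s)$ determines $\beta$ up to sign and integer translation.

By Bombieri and Schmidt [BoS], an equation $|F(r,s)|=1$ with $F$ an irreducible integral binary form of degree $n\ge3$ has $O(n)$ solutions. Thus $M(n)\ll nM^*(n)$, which completes the proof. $\blacksquare$

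## References

[Be] M. Bennett, On the representation of unity by binary cubic forms, *Trans. Amer. Math. Soc.* 353 (2001).

[BEG] A. Bérczes, J.-H. Evertse, K. Győry, On the number of equivalence classes of binary forms of given degree and given discriminant, *Acta Arith.* 113 (2004).

[BeS] F. Beukers, H. P. Schlickewei, The equation $x+y=1$ in finitely generated groups, *Acta Arith.* 78 (1996).

[Bh] M. Bhargava, On the number of monogenizations of a quartic order, with an appendix by S. Akhtari, arXiv:2111.04215.

[BoS] E. Bombieri, W. M. Schmidt, On Thue's equation, *Invent. Math.* 88 (1987).

[E1] J.-H. Evertse, An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma, *Acta Arith.* 73 (1995), 215–248.

[E2] J.-H. Evertse, A survey on monogenic orders, *Publ. Math. Debrecen* 79 (2011).

[E3] J.-H. Evertse, Orders with few rational monogenizations, *Acta Arith.* 210 (2023), 307–335.

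[EG1] J.-H. Evertse, K. Győry, *Discriminant Equations in Diophantine Number Theory*, Cambridge University Press, 2017.

[EG2] J.-H. Evertse, K. Győry, Effective reduction theory of integral polynomials of given discriminant, and related topics, arXiv:2409.02627.

[G1] K. Győry, Sur les polynômes à coefficients entiers et de discriminant donné III, *Publ. Math. Debrecen* 23 (1976).

[G2] K. Győry, Discriminant form and index form equations, in *Algebraic Number Theory and Diophantine Analysis*, de Gruyter, 2000.

[HLX] X.-D. Hou, K. H. Leung, Q. Xiang, A generalization of an addition theorem of Kneser, *J. Number Theory* 97 (2002).

[PR] R. Pollack, M.-F. Roy, On the number of cells defined by a set of polynomials, *C. R. Acad. Sci. Paris* 316 (1993).

[Wo] M. M. Wood, Quartic rings associated to binary quartic forms, *Int. Math. Res. Not.* (2012).

[Ya] J. W. Yap, Quantitative equidistribution of small points for canonical heights, arXiv:2410.21679.

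[Yu] X. Yuan, Big line bundles over arithmetic varieties, *Invent. Math.* 173 (2008).
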